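\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\R}{\mathbb R}
\newcommand{\Per}{\mathcal P}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Lsc}[1]{L^{\rm sc}_{#1,d}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Semiclassical inequalities on arbitrary domains]{Semiclassical inequalities for Dirichlet and Neumann Laplacians on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Berezin--Li--Yau and Kr\"oger inequalities hold, with the semiclassical constant, for some Riesz exponent $\gamma<1$ on all open subsets of $\R^d$ of finite measure. In the Dirichlet case every $\gamma\geq C/\ln d$ is admissible, where $C$ is an absolute constant. We also show that P\'olya's conjectured inequalities hold up to an error of the order of the perimeter, and that the Dirichlet one holds up to a factor which is less than $1.32$ and tends to $1$ as $d\to\infty$.
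\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{P\'olya's conjecture and Riesz means}

Throughout, $d\geq2$ and $\Omega\subset\R^d$ is an open set of finite measure. No regularity, boundedness or connectedness is assumed. Let $-\Delta^{\rm D}_\Omega$ and $-\Delta^{\rm N}_\Omega$ be the Dirichlet and Neumann Laplacians, with form domains $H^1_0(\Omega)$ and $H^1(\Omega)$. For $\sharp\in\{{\rm D},{\rm N}\}$ we write $N^\sharp_\Omega(\lambda)$ for the dimension of the spectral subspace of $[0,\lambda)$; in the Neumann case it may be infinite. We study the inequalities
\begin{equation}\label{eq:main}
\Tr(-\Delta^{\rm D}_\Omega-\lambda)_-^\gamma\leq \Lsc\gamma|\Omega|\lambda^{\gamma+\frac d2}\leq\Tr(-\Delta^{\rm N}_\Omega-\lambda)_-^\gamma\,,\qquad\lambda\geq0\,,
\end{equation}
where the traces mean $N^\sharp_\Omega(\lambda)$ when $\gamma=0$ and
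$$
\Lsc\gamma:=\frac{\Gamma(1+\gamma)}{(4\pi)^{d/2}\,\Gamma(1+\gamma+\frac d2)}\,.
$$
Weyl's law shows that this constant cannot be improved. By the Aizenman--Lieb argument \cite{AL}, each inequality passes from one value of $\gamma$ to all larger ones.

The case $\gamma=0$ is P\'olya's conjecture. It is known for tiling domains \cite{Po,Ke} and for some special shapes, such as the disk \cite{FLPS}. Tang and Wang \cite{TW} recently proved its Dirichlet part for all bounded simply connected planar domains, and the companion paper \cite{TW2} treats the Neumann part for such domains with Lipschitz boundary. For general planar sets the conjecture is open, and for $d\geq3$ it is open even for convex sets.

For general $\Omega$, \eqref{eq:main} is known when $\gamma\geq1$, by work of Berezin \cite{Be}, Li and Yau \cite{LY}, Kr\"oger \cite{Kr} and Laptev \cite{La}. Frank and Larson \cite[Theorems 1.1 and 1.2]{FL} showed that in each dimension there is a $\gamma<1$ for which \eqref{eq:main} holds on all bounded \emph{convex} sets. They left open what happens without convexity.

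\subsection{Semiclassical inequalities without convexity}

Our first theorem removes the convexity assumption.

\begin{theorem}\label{thm:all}
For every $d\geq2$ there is a $\gamma<1$ such that both inequalities in \eqref{eq:main} hold for all open sets $\Omega\subset\R^d$ of finite measure and all $\lambda\geq0$.
\end{theorem}

In the Dirichlet case the admissible range of exponents fills out all of $(0,\infty)$ as the dimension grows.

\begin{theorem}\label{thm:high}
There is an absolute constant $C$ such that for all $d\geq2$, all $\gamma\geq C/\ln d$, all open sets $\Omega\subset\R^d$ of finite measure and all $\lambda\geq0$,
$$
\Tr(-\Delta^{\rm D}_\Omega-\lambda)_-^\gamma\leq \Lsc\gamma|\Omega|\lambda^{\gamma+\frac d2}\,.
$$
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item[(a)] Together, the two theorems give a single exponent $\gamma_*<1$ for which the Dirichlet inequality holds in every dimension.
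\item[(b)] Theorem \ref{thm:high} is new for convex sets too. The critical exponent $\gamma_d^{\rm D}$ of \cite{FL}, which was known to be less than $1$, satisfies $\gamma^{\rm D}_d\leq C/\ln d$. In particular $\gamma_{d-1}^{\rm D}<\frac12$ for large $d$. In these dimensions \cite[Theorem 1.7]{FL} therefore shows, for \emph{every} $\gamma>0$, that the convex sets of unit measure which maximize the Dirichlet Riesz mean converge, up to translations, to a ball as $\lambda\to\infty$.
\item[(c)] We do not prove P\'olya's conjecture, and we have no Neumann analogue of Theorem \ref{thm:high}. For simply connected planar domains the results of \cite{TW,TW2} are stronger than ours. The unspecified constants below can be computed from the proofs, but we have not done so.
\end{enumerate}
\end{remarks}

\subsection{Bounds on the counting functions}

At $\gamma=0$ we obtain P\'olya's inequalities up to a multiplicative error and up to an additive one. Let $\omega_d$ be the volume of the unit ball in $\R^d$ and
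$$
\kappa_d:=\frac{2\,\omega_{d-1}}{\sqrt d\,\omega_d}\Bigl(1+\frac1d\Bigr)^{\frac{d-1}2}.
$$

\begin{theorem}\label{thm:factor}
We have $\kappa_d<\sqrt{2e/\pi}<1.32$. With an absolute constant $C$, for all open $\Omega\subset\R^d$ of finite measure and all $\lambda\geq0$,
\begin{align*}
N^{\rm D}_\Omega(\lambda)&\leq\min\{\kappa_d\,,\,1+Cd^{-1/4}\}\,\Lsc0|\Omega|\lambda^{\frac d2}\,,\\
N^{\rm N}_\Omega(\lambda)&\geq\frac{4\,\omega_{d-1}}{(d+1)\,\omega_d}\,\Lsc0|\Omega|\lambda^{\frac d2}\,.
\end{align*}
\end{theorem}

The factors that follow from the case $\gamma=1$ are $(1+2/d)^{d/2}$, which tends to $e$, and $2/(d+2)$; see \cite{La}. The first was lowered by Wang and Xie \cite{WX,WX2}, and for $d=2$ Speciel \cite{Sp} obtained $3/2$. In the plane our factors are $2\sqrt3/\pi\approx1.103$ and $8/(3\pi)\approx0.849$.

To describe the additive error, let $\chi$ be the characteristic function of $\Omega$, let $\hat\chi$ be its (unitary) Fourier transform, and set
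$$
\Per_\Omega(\lambda):=\int_{\R^d}|\hat\chi(\eta)|^2\bigl(1-e^{-\frac d{2\lambda}|\eta|^2}\bigr)\,d\eta\,.
$$
This is the amount of heat that has left $\Omega$ at time $d/(2\lambda)$ under the free heat flow with initial value $\chi$.

\begin{theorem}\label{thm:per}
With an absolute constant $C$ and a constant $C_d$ depending only on $d$, for all open $\Omega\subset\R^d$ of finite measure and all $\lambda>0$,
\begin{align*}
N^{\rm D}_\Omega(\lambda)&\leq\Lsc0\lambda^{\frac d2}\bigl(|\Omega|+C\,\Per_\Omega(\lambda)\bigr)\,,\\
N^{\rm N}_\Omega(\lambda)&\geq\Lsc0\lambda^{\frac d2}\bigl(|\Omega|-C_d\,\Per_\Omega(\lambda)\bigr)\,.
\end{align*}
\end{theorem}

Formula \eqref{eq:prob} below gives the standard bound $\Per_\Omega(\lambda)\leq\sqrt{d/(2\pi\lambda)}\,\mathrm{Per}(\Omega)$. For sets of finite perimeter the errors are thus of order $\mathrm{Per}(\Omega)\lambda^{(d-1)/2}$. The two-sided estimates for Lipschitz sets in \cite{NS} and for convex sets in \cite[Theorem 5.2]{FL} contain an additional logarithm.

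\subsection{Some comments on the proofs}

The idea of comparing the counting function with the phase of a unitary monodromy, whose determinant is exactly the Weyl term, is due to Tang and Wang \cite{TW}. Their monodromy runs along a boundary curve and is built from complex derivatives. Section \ref{sec:rot} arose from recasting it with a coordinate of $\R^d$ as time. The monodromy then belongs to a matrix Sturm--Liouville problem and the comparison becomes variational, so that neither dimension nor topology plays a role. The remaining $d-1$ variables are treated as internal degrees of freedom, in the spirit of \cite{La,LW}. This gives the explicit constants in Theorem~\ref{thm:factor} and, in Section~\ref{sec:per}, Theorem~\ref{thm:per}.

For Theorem \ref{thm:all} we follow the strategy of \cite{FL}: a gain at $\gamma=1$ is spent on lowering the exponent. In Section \ref{sec:gain} we show that the gain is at least of order $\lambda^{1+d/2}\Per_\Omega(\lambda)$, which matches the error in Theorem \ref{thm:per}. We start from the remainder identities that are also used in \cite{FL,FLP}.

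Theorem \ref{thm:high} is proved in Section \ref{sec:high}. A commutator identity of the type used by Harrell and Stubbe \cite{HS} shows that for large $d$ a smoothed counting function is close to a convex mean of the eigenvalues, and so inherits the gain. The smoothing is then removed by means of Theorem \ref{thm:per}. This last step is what keeps us from reaching $\gamma=0$.

Below, $C,c$ are positive absolute constants and $C_d,c_d$ may depend on $d$. We identify a function of $\xi$ with the corresponding Fourier multiplier.

\section{Counting eigenvalues by a rotation number}\label{sec:rot}

\subsection{A matrix Sturm--Liouville problem}

Let $b,c,q$ be integrable functions on $\R$ whose values are Hermitian $m\times m$ matrices, with $b>0$ almost everywhere. Consider
$$
h[\psi]:=\int_\R\bigl(\langle\psi',b^{-1}\psi'\rangle-\langle\psi,c\psi\rangle\bigr)\,dt
$$
on the space $\mathcal D$ of locally absolutely continuous $\psi\colon\R\to\mathbb C^m$ for which the first term is integrable. Since $b\in L^1$, such a $\psi$ has an integrable derivative and hence limits at $\pm\infty$.

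\begin{lemma}\label{lem:rot}
\begin{enumerate}
\item[(a)] If $b=c=q$, then every subspace of $\{\psi\in\mathcal D:\psi(\pm\infty)=0\}$ on which $h$ is negative definite has dimension at most $\pi^{-1}\int\Tr q\,dt$.
\item[(b)] If $b\geq q$ and $c\geq q$, then $h$ is negative definite on a subspace of $\mathcal D$ of dimension at least $\pi^{-1}\int\Tr q\,dt$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the classical matrix Pr\"ufer transformation, see \cite[Chapter~10]{At}. Let $\rho:=\|c\|+e^{-t^2}$. In $L^2(\R,\rho\,dt)$ the form $h$, with or without the condition $\psi(\pm\infty)=0$, has discrete spectrum contained in $(-1,\infty)$. For $\mu\in\R$ let $\Psi,P$ be the $m\times m$ solutions of
$$
\Psi'=bP\,,\qquad P'=-(c+\mu\rho)\Psi\,,
$$
with $(\Psi,P)=(0,1)$ at $-\infty$ in case (a) and $(\Psi,P)=(1,0)$ in case (b). Then $\Psi^*P$ is Hermitian. Hence $X:=P-i\Psi$ is invertible and $U:=(P+i\Psi)X^{-1}$ is unitary. The multiplicity of $\mu$ as an eigenvalue is $\dim\ker(U(\infty)-1)$ in case (a) and $\dim\ker(U(\infty)+1)$ in case (b).

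If a dot denotes the derivative in either $t$ or $\mu$, then
\begin{equation}\label{eq:Udot}
-iU^*\dot U=2(X^{-1})^*\bigl(P^*\dot\Psi-\Psi^*\dot P\bigr)X^{-1}.
\end{equation}
For the $\mu$-derivative at $t=\infty$ the middle factor is $\int\rho\Psi^*\Psi\,dt>0$. So the eigenphases of $U(\infty)$ increase strictly with $\mu$.

Let $\Theta(t,\mu)$ be the continuous branch of $\arg\det U$ with $\Theta(-\infty,\mu)=0$ in case (a) and $\Theta(-\infty,\mu)=m\pi$ in case (b). For $\mu=-1$ we have $(\Psi^*P)'=P^*bP+\Psi^*(\rho-c)\Psi>0$, and therefore $\operatorname{Im}U=2(X^{-1})^*\Psi^*PX^{-1}>0$ for all $t>-\infty$. Thus at $\mu=-1$ the eigenphases of $U(\infty)$ lie in $(0,\pi)$ and add up to $\Theta(\infty,-1)$. Continue them to $\mu=0$ and call the results $\theta_1,\dots,\theta_m$. In case (a) the number of eigenvalues $\mu\leq0$ is
$$
\sum_j\Bigl\lfloor\frac{\theta_j}{2\pi}\Bigr\rfloor\leq\frac{\Theta(\infty,0)}{2\pi}\,,
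$$
and in case (b) the number of eigenvalues $\mu<0$ is
$$
\sum_j\Bigl\lceil\frac{\theta_j-\pi}{2\pi}\Bigr\rceil\geq\frac{\Theta(\infty,0)-m\pi}{2\pi}\,.
$$
Finally, since $2PX^{-1}=U+1$ and $2i\Psi X^{-1}=U-1$, \eqref{eq:Udot} gives
$$
\partial_t\Theta(t,0)=\tfrac12\Tr\bigl[(U+1)^*b\,(U+1)+(U-1)^*c\,(U-1)\bigr]\,.
$$
This equals $2\Tr q$ in case (a) and is at least $2\Tr q$ in case (b). The lemma now follows from the variational principle.
\end{proof}

We need part (a) in infinite dimensions.

\begin{lemma}\label{lem:upper}
Let $q(t)\geq0$ be a measurable family of operators on a separable Hilbert space $\mathcal H$ with $\int\Tr q\,dt<\infty$, and let $S(t)$ be operators into $\mathcal H$ with $S(t)S(t)^*\leq q(t)$. Let $u\mapsto(\psi_u,g_u)$ be a linear map on a finite-dimensional space $\mathcal V$ such that $\psi_u\in C^1_c(\R;\mathcal H)$, $\psi_u'=Sg_u$ and
$$
\int\|g_u\|^2\,dt<\int\langle\psi_u,q\psi_u\rangle\,dt\qquad\text{for }u\neq0\,.
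$$
Then $\dim\mathcal V\leq\pi^{-1}\int\Tr q\,dt$.
\end{lemma}

\begin{proof}
Take finite rank projections $p\to1$ strongly and put $b:=pqp+\varepsilon e^{-t^2}$ on the range of $p$. Then $\|b^{-1/2}pS\|\leq1$, so $\langle p\psi_u',b^{-1}p\psi_u'\rangle\leq\|g_u\|^2$. Moreover $\int\langle p\psi_u,qp\psi_u\rangle\,dt\to\int\langle\psi_u,q\psi_u\rangle\,dt$. Hence there is a $p$ such that, with $c=b$, we have $h[p\psi_u]<0$ for all $u\neq0$ and all $\varepsilon>0$. Apply Lemma \ref{lem:rot}(a) and let $\varepsilon\to0$.
\end{proof}

\subsection{Application to the Laplacian}

Put $n:=d-1$ and write points of $\R^d$ as $(t,y)\in\R\times\R^n$. Let $\chi_t$ be the characteristic function of the slice $\Omega_t:=\{y:(t,y)\in\Omega\}$. We regard functions on $\R^d$ as functions of $t$ with values in $L^2(\R^n)$. In this subsection and in Subsections \ref{ss:D} and \ref{ss:N}, $\xi\in\R^n$ is dual to $y$ and $B:=\{|\xi|^2<\lambda\}$. For $\Lambda\geq0$ in $L^1(\R^n)$ we have
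\begin{equation}\label{eq:trace}
\frac1\pi\int\Tr\bigl(\Lambda^{1/2}\chi_t\Lambda^{1/2}\bigr)\,dt=(2\pi)^{-d}\,|\Omega|\int_{\R^n}2\Lambda\,d\xi\,.
\end{equation}
For $\Lambda=(\lambda-|\xi|^2)_+^{1/2}$ the right side is the Weyl term $\Lsc0|\Omega|\lambda^{d/2}$.

For the Dirichlet problem we fix a subspace $\mathcal V\subset C_c^\infty(\Omega)$ of dimension $N^{\rm D}_\Omega(\lambda)$ on which
$$
Q[u]:=\int_\Omega\bigl(|\nabla u|^2-\lambda|u|^2\bigr)
$$
is negative definite. The key point will be that both $u(t)$ and $u'(t)$ are supported in $\Omega_t$. For the Neumann problem we use the following lemma.

\begin{lemma}\label{lem:lower}
Let $\Lambda$ be bounded, continuous and positive on $B$, with $\Lambda^{-1}\in L^1(B)$. On the functions with Fourier support in $B$ define
$$
b(t):=\Lambda^{1/2}\chi_t\Lambda^{1/2},\qquad c(t):=\Lambda^{-1/2}\Bigl(\lambda\chi_t-\sum_{\alpha=1}^n\xi_\alpha\chi_t\xi_\alpha\Bigr)\Lambda^{-1/2}.
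$$
Then $N^{\rm N}_\Omega(\lambda)\geq\pi^{-1}\int\bigl(\Tr c-\Tr(c-b)_+\bigr)\,dt$.
\end{lemma}

\begin{proof}
Take finitely many cubes of a grid, with closures in $B$. Let $p$ project onto the functions whose Fourier transform is constant on each of these cubes and zero elsewhere. Let $\Lambda_0$ be the step function equal to $\min\Lambda$ on each cube; it commutes with $p$. On the range of $p$ define
$$
b_0:=p\Lambda_0^{1/2}\bigl((1-\varepsilon)\chi_t+\varepsilon e^{-t^2}\bigr)\Lambda_0^{1/2}p\,,\qquad 0<\varepsilon<1\,,
$$
and let $c_0$ be the compression of $c$ with $\Lambda$ replaced by $\Lambda_0$. Then $0<b_0\leq\Lambda_0$, and $q:=c_0-(c_0-b_0)_+$ satisfies $q\leq b_0$ and $q\leq c_0$.

For $\psi\in\mathcal D$ the restriction $u$ of $\Lambda_0^{-1/2}\psi$ to $\Omega$ belongs to $H^1(\Omega)$, and
$$
Q[u]\leq\int\bigl(\langle\psi',\Lambda_0^{-1}\psi'\rangle-\langle\psi,c_0\psi\rangle\bigr)\,dt\leq\int\bigl(\langle\psi',b_0^{-1}\psi'\rangle-\langle\psi,c_0\psi\rangle\bigr)\,dt\,.
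$$
So Lemma \ref{lem:rot}(b) gives $N^{\rm N}_\Omega(\lambda)\geq\pi^{-1}\int\Tr q\,dt$.

Now let $\varepsilon\to0$, and then refine the grid and exhaust $B$ in such a way that $\Lambda_0^{\pm1/2}\to\Lambda^{\pm1/2}$ in $L^2(B)$. Then $\chi_t\Lambda_0^{\pm1/2}p$ and $\chi_t\xi_\alpha\Lambda_0^{-1/2}p$ converge in Hilbert--Schmidt norm. Hence $b_0\to b$ and $c_0\to c$ in trace norm, with trace norms bounded by a constant times $|\Omega_t|$. The claim follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}, except for the factor $1+Cd^{-1/4}$]
Let $s^2:=\lambda/d$ and $\Lambda:=(\lambda+s^2-|\xi|^2)_+/(2s)$. For $u\in\mathcal V$, since $\chi_tu=u$,
$$
\|\chi_t\Lambda u\|^2\geq2s\langle u,\Lambda u\rangle-s^2\|u\|^2\geq\langle u,(\lambda-|\xi|^2)u\rangle\,.
$$
Hence $\int\|u'\|^2dt<\int\|\chi_t\Lambda u\|^2dt$ for $u\neq0$. Lemma \ref{lem:upper} applies with $\psi_u=\Lambda^{1/2}u$, $g_u=u'$, $S=\Lambda^{1/2}\chi_t$ and $q=SS^*$. Since
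$$
\int_{\R^n}(a-|\xi|^2)_+\,d\xi=\frac{2\,\omega_{d-1}}{d+1}\,a^{\frac{d+1}2},
$$
\eqref{eq:trace} gives the factor $\kappa_d$. Log-convexity of the Gamma function implies $\omega_{d-1}/\omega_d\leq\sqrt{(d+1)/(2\pi)}$, so $\kappa_d\leq\sqrt{2/\pi}\,(1+1/d)^{d/2}<\sqrt{2e/\pi}$.

For the Neumann bound take $\Lambda\equiv\sqrt\lambda$ in Lemma \ref{lem:lower}. Then $c\leq b$ and $\Tr c=(2\pi)^{-n}|\Omega_t|\lambda^{-1/2}\int_B(\lambda-|\xi|^2)\,d\xi$, which gives the stated factor.
\end{proof}

\section{P\'olya's inequalities up to a boundary term}\label{sec:per}

\subsection{Normalization and properties of $\Per_\Omega$}

All the inequalities we have to prove are invariant under scaling. From now on we therefore assume that
$$
\lambda=\frac d2\,,\qquad\text{and we set}\qquad w:=\Lsc0\lambda^{\frac d2}\,,\quad\Per:=\Per_\Omega(\lambda)\,.
$$
In these units, polar coordinates give
\begin{equation}\label{eq:polar}
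(2\pi)^{-d}\int_{\R^d}\Psi(\lambda-|\xi|^2)\,d\xi=w\int_{-\infty}^\lambda\Psi(E)\Bigl(1-\frac E\lambda\Bigr)^{\lambda-1}dE\,.
\end{equation}

\begin{lemma}\label{lem:P}
There are absolute constants $C$ and $\varepsilon_0\in(0,\frac12]$ such that
\begin{gather}
\Per_\Omega(\lambda/s)\leq2\sqrt s\,\Per\qquad\text{for }s\geq1\,,\label{eq:P1}\\
\int|\hat\chi|^2\min\{|\eta|^{3/2},1\}\,d\eta\leq C\Per\,,\qquad\int_{|\eta|>\varepsilon_0}|\hat\chi|^2\,d\eta\geq\tfrac12\Per\,.\label{eq:P2}
\end{gather}
\end{lemma}

\begin{proof}
Since $\chi$ is a characteristic function,
\begin{equation}\label{eq:shift}
\|\chi(\cdot+z)-\chi\|_{L^1}=\|\chi(\cdot+z)-\chi\|_{L^2}^2=2\int|\hat\chi|^2(1-\cos z\cdot\eta)\,d\eta\,.
\end{equation}
With a standard Gaussian vector $Z$ it follows that
\begin{equation}\label{eq:prob}
\Per_\Omega(\lambda/s)=\int|\hat\chi|^2(1-e^{-s|\eta|^2})\,d\eta=\tfrac12\,\mathbb E\,\|\chi(\cdot+\sqrt{2s}\,Z)-\chi\|_{L^1}\,.
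\end{equation}
This is increasing in $s$, and by the triangle inequality it is at most $k\Per$ for $s=k^2$, $k\in\mathbb N$. That proves \eqref{eq:P1}. The first bound in \eqref{eq:P2} follows from \eqref{eq:P1} and
$$
\min\{|\eta|^{3/2},1\}\leq C\int_1^\infty(1-e^{-s|\eta|^2})\,s^{-7/4}\,ds\,.
$$
The second follows from the first, because $1-e^{-|\eta|^2}\leq\varepsilon_0^{1/2}|\eta|^{3/2}$ for $|\eta|\leq\varepsilon_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:per} in the Dirichlet case}\label{ss:D}

On $L^2(\R^n)$ let $A:=\lambda-|\xi|^2$, $\Lambda:=A_+^{1/2}$ and $\Gamma:=A_-^{1/2}$. Let $\Pi$ be the characteristic function of $B$, let $\Pi^\perp:=1-\Pi$, and put
$$
Y_t:=(1-\chi_t)\Lambda\chi_t=(1-\chi_t)[\Lambda,\chi_t]\,.
$$
For $u\in\mathcal V$ write $u_1:=\Pi u$ and $u_2:=\Pi^\perp u$. Then
$$
\|\Lambda u\|^2=\|\chi_t\Lambda u\|^2+\|Y_tu\|^2\leq\|\chi_t\Lambda u\|^2+2\|Y_tu_1\|^2+2\|Y_tu_2\|^2,
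$$
and so $Q\geq Q_1+Q_2$ with
\begin{align*}
Q_1[u]&:=\int\bigl(\|u_1'\|^2+\tfrac12\|u_2'\|^2-\|\chi_t\Lambda u\|^2-2\|Y_tu_1\|^2\bigr)\,dt\,,\\
Q_2[u]&:=\int\bigl(\tfrac12\|u_2'\|^2+\|\Gamma u_2\|^2-2\|Y_tu_2\|^2\bigr)\,dt\,.
\end{align*}
Consequently $\dim\mathcal V\leq N_1+N_2$, where $N_i$ is the negative index of $Q_i$ on $\mathcal V$.

\emph{Step 1. Bounds on $N_1$ and $N_2$.} Let $\psi_u:=\Lambda^{1/2}u$. Since $u'=\chi_tu'$, we have $\psi_u'=Sg_u$ with
$$
g_u:=(u_1',2^{-1/2}u_2')\,,\qquad S:=\bigl(\Lambda^{1/2}\chi_t\Pi,\ \sqrt2\,\Lambda^{1/2}\chi_t\Pi^\perp\bigr)\,.
$$
Let $Z_t:=Y_t\Pi|A|^{-1/4}$, so that $Y_tu_1=Z_t\psi_u$, and
$$
q:=SS^*+2Z_t^*Z_t=\Lambda^{1/2}\chi_t\Lambda^{1/2}+\Lambda^{1/2}\chi_t\Pi^\perp\chi_t\Lambda^{1/2}+2Z_t^*Z_t\,.
$$
Then $Q_1[u]\geq\int(\|g_u\|^2-\langle\psi_u,q\psi_u\rangle)\,dt$. By Lemma \ref{lem:upper} and \eqref{eq:trace},
$$
N_1\leq w|\Omega|+\frac1\pi\int\bigl(\|\Pi^\perp\chi_t\Lambda^{1/2}\|_\HS^2+2\|Z_t\|_\HS^2\bigr)\,dt\,.
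$$

For $N_2$ we use the Birman--Schwinger principle. Let $\mathcal K:=-\frac12\partial_t^2+\Gamma^2$. If $Q_2[u]<0$, then the operator $\sqrt2\,Y\Pi^\perp\mathcal K^{-1/2}$ on $L^2(\R^d)$ strictly increases the norm of $\mathcal K^{1/2}u_2$. So $N_2$ is at most its squared Hilbert--Schmidt norm. As $\int(\frac12\tau^2+\Gamma^2)^{-1}\frac{d\tau}{2\pi}=(\sqrt2\,\Gamma)^{-1}$, this means
$$
N_2\leq\sqrt2\int\|Y_t\Pi^\perp|A|^{-1/4}\|_\HS^2\,dt\,.
$$
Replacing $Y_t$ by $[\Lambda,\chi_t]$ only increases these norms. Writing them in Fourier space, we find
\begin{equation}\label{eq:Derr}
N^{\rm D}_\Omega(\lambda)\leq w|\Omega|+C(2\pi)^{-n}\int_\R\int_{\R^n}|\hat\chi_t(\eta)|^2M(\eta)\,d\eta\,dt\,,
\end{equation}
where
$$
M(\eta):=\int_{\R^n}\Bigl(\Lambda(\xi)\,\Pi^\perp(\xi+\eta)+\frac{(\Lambda(\xi+\eta)-\Lambda(\xi))^2}{|A(\xi)|^{1/2}}\Bigr)d\xi\,.
$$

\emph{Step 2. A bound on $M$ that is uniform in $d$.} First let $M_1$ be the same integral for $n=1$ and $\lambda=1$. It is bounded, because $\Lambda\leq1$, the integrand is supported in two intervals of length $2$, and $|1-\xi^2|^{-1/2}$ is uniformly locally integrable. For $|\eta|\leq\frac12$ the first term contributes at most $C|\eta|^{3/2}$. So does the second, because
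$$
(\Lambda(\xi+\eta)-\Lambda(\xi))^2\leq C\min\{|\eta|,\eta^2/r\}\qquad\text{with }r:=\bigl||\xi|-1\bigr|\,.
$$
Thus $M_1(\eta)\leq C\min\{|\eta|^{3/2},1\}$.

In general, let $\xi_\perp\in\R^{d-2}$ be the component of $\xi$ orthogonal to $\eta$ and put $k:=(\lambda-|\xi_\perp|^2)_+^{1/2}$. By scaling,
$$
M(\eta)=\int_{k>0}k^2M_1(|\eta|/k)\,d\xi_\perp\leq C\min\Bigl\{|\eta|^{3/2}\int k^{1/2}\,d\xi_\perp\,,\ \int k^2\,d\xi_\perp\Bigr\}\,.
$$
(For $d=2$ there is no integration.) Here
$$
\frac{\int k^{1/2}\,d\xi_\perp}{\int k^2\,d\xi_\perp}=\frac{\Gamma(\frac54)\,\Gamma(1+\lambda)}{\lambda^{3/4}\,\Gamma(\frac14+\lambda)}\leq C\,,\qquad(2\pi)^{-n}\int k^2\,d\xi_\perp=2w\,.
$$
Therefore $(2\pi)^{-n}M(\eta)\leq Cw\min\{|\eta|^{3/2},1\}$. By Plancherel's theorem in $t$ and \eqref{eq:P2}, the last term in \eqref{eq:Derr} is at most $Cw\Per$. \qed

\subsection{Proof of Theorem \ref{thm:per} in the Neumann case}\label{ss:N}

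Apply Lemma \ref{lem:lower} with $\Lambda=(\lambda-|\xi|^2)^{1/2}$. Then $\pi^{-1}\int\Tr c\,dt=w|\Omega|$, so it suffices to prove that $\int\|c-b\|_1\,dt\leq C_d\Per$, where $\|\cdot\|_1$ is the trace norm.

Write $\Lambda=\Lambda(\xi)$ and $\Lambda'=\Lambda(\xi')$. The operator $c-b$ has the kernel $(2\pi)^{-n/2}\hat\chi_t(\xi-\xi')$ times
$$
\frac{\lambda-\xi\cdot\xi'-\Lambda\Lambda'}{\sqrt{\Lambda\Lambda'}}=\frac{(\xi-\xi')\cdot(\Lambda'\xi-\Lambda\xi')}{(\Lambda+\Lambda')\sqrt{\Lambda\Lambda'}}\,.
$$
Choose a real Schwartz function $\zeta$ on $\R^n$ such that convolution with $\zeta$ acts as the identity on frequencies of length at most $2\sqrt\lambda$. Put $\theta_{\alpha,t}:=-i\partial_\alpha\zeta*\chi_t$. Since $(\Lambda+\Lambda')^{-1}=\int_0^\infty e^{-s\Lambda}e^{-s\Lambda'}ds$, we obtain
$$
c-b=2\operatorname{Re}\sum_{\alpha=1}^n\int_0^\infty\xi_\alpha\Lambda^{-1/2}e^{-s\Lambda}\,\theta_{\alpha,t}\,\Lambda^{1/2}e^{-s\Lambda}\,ds\,.
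$$
For multipliers $f,g$ one has $\|f\theta g\|_1\leq\|f\|_{L^2}\|\theta\|_{L^1}\|g\|_{L^2}$, as one sees by splitting $\theta$ into two factors in $L^2$. Moreover $\int_B\Lambda^{\pm1}e^{-2s\Lambda}d\xi\leq C_d(1+s)^{-2\mp1}$. Hence $\|c-b\|_1\leq C_d\sum_\alpha\|\theta_{\alpha,t}\|_{L^1}$. Finally, as $\partial_\alpha\zeta$ has integral zero,
$$
\int\|\theta_{\alpha,t}\|_{L^1}\,dt\leq\int_{\R^n}|\partial_\alpha\zeta(z)|\,\|\chi(\cdot-(0,z))-\chi\|_{L^1(\R^d)}\,dz\,.
$$
By \eqref{eq:shift} the last norm is at most $C(1+|z|^2)\Per$, which completes the proof. \qed

\medskip

Combining Theorem \ref{thm:per} with \eqref{eq:P1}, we get for all $0<\mu\leq\lambda$
\begin{equation}\label{eq:allmu}
N^{\rm D}_\Omega(\mu)-Cw\Per\leq\Lsc0|\Omega|\mu^{\frac d2}\leq N^{\rm N}_\Omega(\mu)+C_dw\Per\,.
\end{equation}

\section{Improved inequalities and the proof of Theorem \ref{thm:all}}\label{sec:gain}

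From now on $\xi$ ranges over $\R^d$.

\subsection{A comparison operator}

Define
$$
\varphi(x):=\begin{cases}x&\text{if }x\geq\frac12\,,\\ \frac12e^{2x-1}&\text{if }x\leq\frac12\,,\end{cases}
\qquad\qquad F(\xi):=\varphi(\lambda+2-|\xi|^2)\,.
$$
The operator $\chi F\chi$ on $L^2(\Omega)$ is positive and of trace class. Let $v_j$ be an orthonormal basis of its eigenfunctions, with eigenvalues $\mu_j=E_j+2$ in non-increasing order. Since $\varphi(x)\geq x$, the variational principle gives
\begin{equation}\label{eq:minmax}
\lambda-\lambda_j^{\rm D}(\Omega)\leq E_j\,,
\end{equation}
where $\lambda_j^{\rm D}(\Omega)$ are the Dirichlet eigenvalues. For a function $\Psi$ that vanishes on $(-\infty,0]$ put
$$
W[\Psi]:=(2\pi)^{-d}|\Omega|\int\Psi(\lambda-|\xi|^2)\,d\xi\,,\qquad\mathcal G[\Psi]:=W[\Psi]-\sum_j\Psi(E_j)\,.
$$
We have $\Psi(\lambda-|\xi|^2)=\Psi(F-2)$, $\sum_j|\hat v_j|^2=(2\pi)^{-d}|\Omega|$ and $\int(F-\mu_j)|\hat v_j|^2d\xi=0$. Hence
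\begin{equation}\label{eq:G}
\mathcal G[\Psi]=\sum_j\int\bigl(\Psi(F-2)-\Psi(E_j)-\Psi'(E_j)(F-\mu_j)\bigr)|\hat v_j|^2\,d\xi\,,
\end{equation}
where at a corner of $\Psi$ we take the left derivative.

\begin{lemma}\label{lem:gainD}
For $0\leq E\leq\frac12$ we have $\mathcal G[(\cdot-E)_+]\geq cw\Per$.
\end{lemma}

\begin{proof}
Let $P$ and $P'$ be the projections in $L^2(\R^d)$ onto the span of the $v_j$ with $E_j>E$ and with $E_j\leq E$, respectively, so that $P+P'=\chi$. Let $\delta:=\varepsilon_0/6$, and let $\Pi_\pm$ be the characteristic functions of the sets $\{\pm(F-2-E)\geq\delta\}$. By \eqref{eq:G},
\begin{align*}
\mathcal G[(\cdot-E)_+]&\geq\delta\bigl(\|\Pi_+P'\|_\HS^2+\|P\Pi_-\|_\HS^2\bigr)\geq\tfrac\delta2\|\Pi_+\chi\Pi_-\|_\HS^2\\
&=\tfrac\delta2(2\pi)^{-d}\iint|\hat\chi(\eta)|^2\,\Pi_+(\xi)\,\Pi_-(\xi+\eta)\,d\xi\,d\eta\,.
\end{align*}
Let $|\eta|>\varepsilon_0$. Then $\Pi_+(\xi)\Pi_-(\xi+\eta)=1$ whenever
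$$
E+\delta\leq\lambda-|\xi|^2\leq E+2\delta\qquad\text{and}\qquad\xi\cdot\eta\geq|\eta|/4\,.
$$
By \eqref{eq:polar} the shell given by the first condition has measure at least $c(2\pi)^dw$. On it $|\xi|^2\geq d/8$. The second condition therefore holds on a fraction of the shell that is positive for each $d\geq2$ and is bounded below by a Gaussian tail probability as $d\to\infty$. The lemma follows from \eqref{eq:P2}.
\end{proof}

\subsection{Improved Berezin--Li--Yau and Kr\"oger inequalities}

\begin{proposition}\label{prop:gain}
We have
$$
\Tr(-\Delta^{\rm D}_\Omega-\lambda)_-+cw\Per\leq\Lsc1|\Omega|\lambda^{1+\frac d2}\leq\Tr(-\Delta^{\rm N}_\Omega-\lambda)_--c_dw\Per\,.
$$
\end{proposition}

\begin{proof}
The first inequality follows from \eqref{eq:minmax} and Lemma \ref{lem:gainD} with $E=0$.

For the second we may assume that the trace is finite. Let $H_\pm:=(-\Delta^{\rm N}_\Omega-\lambda)_\pm^{1/2}$ and $e_\xi(x):=e^{i\xi\cdot x}$, which belongs to $H^1(\Omega)$. Then
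\begin{equation}\label{eq:N1}
\langle H_+e_\xi,H_+e_{\xi'}\rangle-\langle H_-e_\xi,H_-e_{\xi'}\rangle=(2\pi)^{\frac d2}(\xi\cdot\xi'-\lambda)\,\hat\chi(\xi-\xi')\,.
\end{equation}
By Plancherel's theorem the trace equals $(2\pi)^{-d}\int\|H_-e_\xi\|^2d\xi$. Using \eqref{eq:N1} with $\xi=\xi'$, we see that it exceeds the Weyl term by $(2\pi)^{-d}\mathcal R$, where
$$
\mathcal R:=\int_{|\xi|^2<\lambda}\|H_+e_\xi\|^2\,d\xi+\int_{|\xi'|^2>\lambda}\|H_-e_{\xi'}\|^2\,d\xi'\,.
$$
The map $g\mapsto\int g(\xi)(1+|\xi|^2)^{-1/2}e_\xi\,d\xi$ is bounded from $L^2(\R^d)$ to $H^1(\Omega)$, with norm at most $(2\pi)^{d/2}$. By duality,
$$
\int\frac{|\langle v,H_\pm e_\xi\rangle|^2}{1+|\xi|^2}\,d\xi\leq C_d\|v\|^2\qquad\text{for }v\in L^2(\Omega)\,.
$$
We apply this in the variable $\xi'$ to the first term in \eqref{eq:N1} and in the variable $\xi$ to the second. This gives $\int|\hat\chi|^2M_{\rm N}\,d\eta\leq C_d\mathcal R$ with
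$$
M_{\rm N}(\eta):=\int_{|\xi|^2<\lambda<|\xi+\eta|^2}\frac{(\xi\cdot(\xi+\eta)-\lambda)^2}{1+|\xi+\eta|^2}\,d\xi\,.
$$
The function $M_{\rm N}$ is continuous, positive away from the origin, and has a positive limit at infinity. So $M_{\rm N}\geq c_d$ for $|\eta|>\varepsilon_0$, and \eqref{eq:P2} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}

For $0<\gamma<1$ and $0\leq E\leq\lambda$,
$$
E^\gamma=\gamma\lambda^{\gamma-1}E+\gamma\int_0^E(s^{\gamma-1}-\lambda^{\gamma-1})\,ds\,.
$$
Consequently
$$
\Tr(-\Delta^\sharp_\Omega-\lambda)_-^\gamma=\gamma\lambda^{\gamma-1}\Tr(-\Delta^\sharp_\Omega-\lambda)_-+\gamma\int_0^\lambda(s^{\gamma-1}-\lambda^{\gamma-1})\,N^\sharp_\Omega(\lambda-s)\,ds\,,
$$
and the Weyl terms satisfy the same identity. The weight $\gamma(s^{\gamma-1}-\lambda^{\gamma-1})$ is non-negative and has integral $(1-\gamma)\lambda^\gamma$. By Proposition \ref{prop:gain} and \eqref{eq:allmu}, both inequalities in \eqref{eq:main} hold with room to spare of at least
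$$
\bigl(c_d\gamma-C_d(1-\gamma)\bigr)\lambda^\gamma w\Per\,.
$$
This is non-negative when $\gamma$ is close enough to $1$, depending only on $d$. \qed

\section{The Dirichlet problem in high dimensions}\label{sec:high}

\subsection{Smoothed counting functions}

The next proposition says that for large $d$ a semiclassical inequality holds for every monotone function that is not too rough.

\begin{proposition}\label{prop:smooth}
Let $d\geq16$. Let $f\in C^2(\R)$ be non-decreasing, with $f=0$ on $(-\infty,0]$ and
$$
K:=\sup_{E\geq0}\bigl(f'(E)+(2+E)|f''(E)|\bigr)<\infty\,.
$$
Then
$$
\sum_jf(\lambda-\lambda_j^{\rm D}(\Omega))\leq W[f]+\bigl(CKd^{-1/2}-cf(\tfrac12)\bigr)w\Per\,.
$$
\end{proposition}

\begin{proof}
Both sides converge when $\Omega$ is exhausted by bounded open subsets, so we may assume that $\Omega$ is bounded. By \eqref{eq:minmax} it suffices to estimate $\sum_jf(E_j)$. Let $\Phi(E):=\int_0^Ef$.

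\emph{Step 1. A commutator identity.} Let $G:=\sqrt F$ and $T:=G\chi G$ on $L^2(\R^d)$. The functions $\phi_j:=\mu_j^{-1/2}Gv_j$ are orthonormal and satisfy $T\phi_j=\mu_j\phi_j$. We complete them to a basis by vectors in $\ker T$, for which $\mu_j=0$ and $E_j=-2$. Put
$$
\beta(\xi):=(\varphi'/\varphi)(\lambda+2-|\xi|^2)\,,\qquad Y_\alpha:=\xi_\alpha\beta\,,\qquad\alpha=1,\dots,d\,.
$$
Then $\partial_\alpha G=-Y_\alpha G$, and hence $[x_\alpha,T]=-i(Y_\alpha T+TY_\alpha)$. If $\mu_j>0$, then $x_\alpha\phi_j$, $\xi_\alpha\phi_j$ and $Y_\alpha\phi_j$ are square integrable. Fix $\alpha$ and suppress it in matrix elements. For $\mu_j+\mu_k>0$ we get
$$
(\mu_j-\mu_k)\,x_{kj}=-i(\mu_j+\mu_k)\,Y_{kj}\,.
$$
On the other hand, $[x_\alpha,\xi_\alpha]=i$ gives
$$
i\sum_j\Phi(E_j)=\sum_{j,k}(\Phi(E_k)-\Phi(E_j))\,\xi_{jk}\,x_{kj}\,.
$$
Only finitely many $E_j$ are positive, so all these sums converge absolutely. Combining the two relations,
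$$
\sum_j\Phi(E_j)=\sum_{j,k}(\mu_j+\mu_k)\,\frac{\Phi(E_j)-\Phi(E_k)}{E_j-E_k}\,\xi_{jk}Y_{kj}\,.
$$
When $\mu_j=\mu_k>0$ we have $Y_{kj}=0$, and we read the quotient as $f(E_j)$.

Write the coefficient as $\mu_jf(E_j)+\mu_kf(E_k)+\Delta_{jk}$, that is,
\begin{align*}
\Delta_{jk}={}&(\mu_j+\mu_k)\Bigl(\frac{\Phi(E_j)-\Phi(E_k)}{E_j-E_k}-\frac{f(E_j)+f(E_k)}2\Bigr)\\
&-\tfrac12(\mu_j-\mu_k)(f(E_j)-f(E_k))\,.
\end{align*}
We claim that $|\Delta_{jk}|\leq CK(\mu_j-\mu_k)^2$. For the second term this is clear. For the first, let $\mu_j\geq\mu_k$. If $\mu_j\leq2\mu_k$, use the error bound of the trapezoidal rule and $(2+E)|f''(E)|\leq K$. If $\mu_j>2\mu_k$, use $f'\leq K$ and $\mu_j+\mu_k\leq3(\mu_j-\mu_k)$.

Averaging over $\alpha$ and recalling that $d=2\lambda$, we obtain
\begin{equation}\label{eq:virial}
\sum_j\Phi(E_j)=\frac1\lambda\sum_jf(E_j)\int|\xi|^2\beta F\,|\hat v_j|^2\,d\xi+\mathcal E\,,
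\end{equation}
where
\begin{equation}\label{eq:E}
|\mathcal E|\leq\frac{CK}d\Bigl(\sum_\alpha\|[\xi_\alpha,T]\|_\HS^2\Bigr)^{1/2}\Bigl(\sum_\alpha\|[Y_\alpha,T]\|_\HS^2\Bigr)^{1/2}.
\end{equation}

\emph{Step 2. Bounds on the commutators.} For $r\geq0$ we have
\begin{equation}\label{eq:int}
(2\pi)^{-d}\int\Bigl(1+\frac{|\zeta|^2}d\Bigr)^2\varphi(\lambda+2-r-|\zeta|^2)^2\,d\zeta\leq Cwe^{-r/4}.
\end{equation}
Indeed, $(1-E/\lambda)^{\lambda-1}\leq\max\{e^{-E},e^{-E/2}\}$ and $1+|\zeta|^2/d\leq2+|E|$ for $E=\lambda-|\zeta|^2$. By \eqref{eq:polar} the left side is therefore at most
$$
Cw\int_\R\varphi(E+2-r)^2\max\{e^{-2E},e^{-E/4}\}\,dE\,,
$$
and it remains to shift $E$ by $r$.

Write $\xi=\zeta+\eta/2$ and $\xi'=\zeta-\eta/2$. Since $\varphi$ is log-concave,
$$
F(\xi)F(\xi')\leq\varphi\bigl(\lambda+2-\tfrac14|\eta|^2-|\zeta|^2\bigr)^2.
$$
The kernel of $T$ in Fourier space is $(2\pi)^{-d/2}G(\xi)\hat\chi(\eta)G(\xi')$. So \eqref{eq:int} gives
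$$
\sum_\alpha\|[\xi_\alpha,T]\|_\HS^2\leq Cw\int|\hat\chi|^2|\eta|^2e^{-|\eta|^2/16}\,d\eta\leq Cw\Per\,.
$$
The function $\varphi'/\varphi$ is bounded by $2$ and is $4$-Lipschitz. Hence
$$
\sum_\alpha|Y_\alpha(\xi)-Y_\alpha(\xi')|^2\leq C\bigl(|\eta|^2+|\zeta|^2(\zeta\cdot\eta)^2\bigr)\,.
$$
The average of the right side over the direction of $\zeta$ is at most $Cd|\eta|^2(1+|\zeta|^2/d)^2$. In the same way as before we get $\sum_\alpha\|[Y_\alpha,T]\|_\HS^2\leq Cdw\Per$. By \eqref{eq:E},
\begin{equation}\label{eq:E2}
|\mathcal E|\leq CKd^{-1/2}w\Per\,.
\end{equation}

We also need a bound on $[F,\chi]$. By symmetry $\int|\partial_1F|^2d\xi\leq16d^{-1}\int|\xi|^2F^2d\xi$, so \eqref{eq:int} with $r=0$ gives
$$
(2\pi)^{-d}\int|F(\xi+\eta)-F(\xi)|^2\,d\xi\leq Cw\min\{|\eta|^2,1\}\,.
$$
It follows that
\begin{equation}\label{eq:var}
\sum_j\int(F-\mu_j)^2|\hat v_j|^2\,d\xi=\|(1-\chi)F\chi\|_\HS^2\leq\|[F,\chi]\|_\HS^2\leq Cw\Per\,.
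\end{equation}

\emph{Step 3. Conclusion.} Where $F\geq\frac12$ we have $|\xi|^2\beta F=\lambda+2-F$, and elsewhere $|\xi|^2\beta F\geq0$. With $\ell_j:=\int_{F<1/2}|\hat v_j|^2d\xi$, the integral in \eqref{eq:virial} is therefore at least $\lambda-E_j-(\lambda+2)\ell_j$. Let $f_1(E):=Ef(E)$. Since $\lambda\geq8$,
$$
\sum_jf(E_j)\leq\sum_j\Phi(E_j)+\frac1\lambda\sum_jf_1(E_j)+\frac54\sum_jf(E_j)\,\ell_j+|\mathcal E|\,.
$$
An integration by parts in \eqref{eq:polar} shows that $W[f]=W[\Phi]+\lambda^{-1}W[f_1]$. Thus
$$
\sum_jf(E_j)-W[f]\leq-\mathcal G[\Phi]+\frac54\sum_jf(E_j)\,\ell_j+\frac{|\mathcal G[f_1]|}\lambda+|\mathcal E|\,.
$$

As $\Phi$ is convex, the integrand in \eqref{eq:G} with $\Psi=\Phi$ is non-negative. Where $F<\frac12$, the expression in parentheses there equals $f(E_j)(E_j+2-F)-\Phi(E_j)$. This is at least $\frac32f(E_j)$, because $\Phi(E)\leq Ef(E)$. Hence
$$
\frac54\sum_jf(E_j)\,\ell_j\leq\frac56\,\mathcal G[\Phi]\,.
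$$
By Lemma \ref{lem:gainD},
$$
\mathcal G[\Phi]=\int_0^\infty f'(E)\,\mathcal G[(\cdot-E)_+]\,dE\geq cf(\tfrac12)\,w\Per\,.
$$
Finally, $|f_1''|\leq2K$, so \eqref{eq:G} and \eqref{eq:var} give $|\mathcal G[f_1]|\leq CKw\Per$. Together with \eqref{eq:E2} these bounds prove the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:high}}

By the Berezin--Li--Yau inequality we may assume that $\gamma<1$. If the constant in the theorem is large, then $\gamma\geq C/\ln d$ forces $d\geq16$. Let $\sigma\colon\R\to[0,1]$ be smooth and non-decreasing, with $\sigma=0$ on $(-\infty,\frac12]$ and $\sigma=1$ on $[1,\infty)$. With $\varepsilon:=d^{-1/8}$ we decompose $E_+^\gamma=f(E)+g(E)$, where
$$
f(E):=\gamma\int_0^{E_+}s^{\gamma-1}\sigma(s/\varepsilon)\,ds\,.
$$
The function $g$ is non-decreasing and $0\leq g\leq\varepsilon^\gamma$. By \eqref{eq:allmu},
$$
\sum_jg(\lambda-\lambda_j^{\rm D}(\Omega))=\int_0^\lambda g'(E)\,N^{\rm D}_\Omega(\lambda-E)\,dE\leq W[g]+C\varepsilon^\gamma w\Per\,.
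$$
The function $f$ satisfies the hypotheses of Proposition \ref{prop:smooth} with $K\leq C\varepsilon^{-2}$, and $f(\frac12)\geq\frac12-\varepsilon^\gamma$. Adding the two bounds,
$$
\Tr(-\Delta^{\rm D}_\Omega-\lambda)_-^\gamma\leq\Lsc\gamma|\Omega|\lambda^{\gamma+\frac d2}+\bigl(Cd^{-\gamma/8}+Cd^{-1/4}-c\bigr)w\Per\,.
$$
Since $d^{-1/4}\leq d^{-\gamma/8}$, the last term is non-positive as soon as $\gamma\ln d$ exceeds an absolute constant. \qed

\subsection{End of the proof of Theorem \ref{thm:factor}}

Apply Proposition \ref{prop:smooth} to $f(E):=\sigma(E/\varepsilon)$, with $\sigma$ as above and $\varepsilon:=C_1d^{-1/4}$. If $d$ is so large that $\varepsilon\leq\frac12$, then $f(\frac12)=1$ and $Kd^{-1/2}\leq CC_1^{-2}$. For a large absolute constant $C_1$ we obtain
$$
N^{\rm D}_\Omega(\lambda-\varepsilon)\leq W[f]\leq w|\Omega|\leq(1+C\varepsilon)\,\Lsc0|\Omega|(\lambda-\varepsilon)^{\frac d2}.
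$$
As $\Omega$ is arbitrary, scaling gives the same bound at every energy. The finitely many remaining dimensions are covered by the factor $\kappa_d$ after increasing $C$. \qed

\end{document}
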